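# Strong solutions of the Francfort–Marigo fracture model in three-dimensional linear elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Francfort–Marigo model of quasistatic brittle fracture has a solution with closed cracks in three-dimensional linearized elasticity, for smooth data. No curvature term, topological restriction or bound on the displacement is imposed. We first construct weak evolutions in every dimension, using a new piecewise Korn–Poincaré inequality. We then show that in dimensions two and three the cracks of every weak evolution are closed up to a null set.

## 1. Introduction and results

Francfort and Marigo [FM] model crack growth by minimizing, at each time, elastic energy plus crack area among closed cracks containing the earlier ones. Kružík, Mariano and Mucci [KMM, §2.2] name the obstacle: "in three dimensions we cannot control minimizing sequences of surfaces". They therefore add curvature terms and solve a static problem, pointing to the continuous-time limit as the next step. We solve the continuous-time problem for a linearly elastic body, with Griffith's energy unmodified.

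### Setting

Write $\mathcal H=\mathcal H^{n-1}$. Let $\Omega\subset\Omega'\subset\mathbb R^n$ be bounded Lipschitz domains, with Dirichlet boundary $\partial_D\Omega=\Omega'\cap\partial\Omega$. Let $\mathbb C$ be a constant, symmetric, positive definite operator on symmetric matrices. Put $\langle\xi,\eta\rangle_A=\int_A\mathbb C\xi:\eta$, with norm $\|\cdot\|_A$. We omit $A$ when $A=\Omega$.

The space $GSBD^p$ of [DM] consists of the generalized special functions of bounded deformation with strain $e(u)\in L^p$ and jump set $J_u$ of finite $\mathcal H$-measure. Set
$$V=\{v\in GSBD^2(\Omega'):v=0\text{ a.e. outside }\Omega\}.$$
A *crack* is a countably $(n-1)$-rectifiable Borel subset of $\Omega\cup\partial_D\Omega$ of finite measure. Inclusions between cracks are understood up to $\mathcal H$-null sets.

Fix an initial crack $K_{\rm in}$ and a datum $g\in W^{1,1}(0,T;H^1(\mathbb R^n;\mathbb R^n))$. A *quasistatic evolution* consists of displacements $u(t)\in g(t)+V$ and cracks $K(t)\supset J_{u(t)}$ with the following properties, where $\mathcal E(t)=\|e(u(t))\|^2+\mathcal H(K(t))$.

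- **(E1)** $K_{\rm in}\subset K(s)\subset K(t)$ for $s\le t$.
- **(E2)** $\mathcal E(t)\le\|e(v)\|^2+\mathcal H(K(t)\cup J_v)$ for all $v\in g(t)+V$. At $t=0$ this holds with $K_{\rm in}$ in place of $K(0)$ on the right.
- **(E3)** $\mathcal E(t)=\mathcal E(0)+2\int_0^t\langle e(u),e(\dot g)\rangle\,ds$.

### Previous results

Evolutions of planar cracks with a bounded number of components were constructed by Dal Maso and Toader [DT] and by Chambolle [Ch]. Without that restriction, Francfort and Larsen [FL] constructed weak evolutions for scalar displacements. This was extended in [DFT, DL] to energies that control the full deformation gradient.

For linearized elasticity, weak existence was known only for $n=2$, by Friedrich and Solombrino [FS]. Their proof uses Friedrich's piecewise Korn inequality [Fr], which has been available only in the plane (see the discussion in [La]).

The crack of a weak evolution could a priori be dense. Closedness is known for a single minimization [DCL, CFI, CCI, CC2, FLS]. For unrestricted continuous-time evolutions it was known only in the planar scalar case, by Babadjian and Giacomini [BG].

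### New results

**Theorem 1.** A quasistatic evolution exists in every dimension $n\ge2$.

**Theorem 2.** Let $n\in\{2,3\}$ and let $K_{\rm in}$ be relatively closed in $\Omega'$. Assume one of the following:

- (a) $g\in W^{1,1}(0,T;H^3)$. Put $O=\Omega$.
- (b) $\partial_D\Omega$ is smooth and $g\in W^{1,1}(0,T;H^m)$ for all $m$. Put $O=\Omega'$.

For every quasistatic evolution and every $t$, the measure $\mu_t=\mathcal H\llcorner K(t)$ satisfies
$$\mathcal H\big((O\cap\operatorname{spt}\mu_t)\setminus K(t)\big)=0.$$
Moreover, for each compact $A\subset O\setminus K_{\rm in}$ there is $c>0$, independent of $t$, such that
$$\mu_t(B_r(x))\ge c\,r^{144}\qquad(x\in A\cap\operatorname{spt}\mu_t,\ r\le1).\tag{1.1}$$

**Corollary 3 (strong solutions).** Under the assumptions of Theorem 2(b), there is an evolution $(u(t),\Gamma(t))$ whose cracks are increasing and relatively closed in $\Omega\cup\partial_D\Omega$. The displacement is smooth in $(\Omega\cup\partial_D\Omega)\setminus\Gamma(t)$. The pair minimizes $\|e(v)\|^2+\mathcal H(\Gamma)$ among relatively closed $\Gamma\supset\Gamma(t)$ and $v\in H^1_{\rm loc}(\Omega'\setminus\Gamma)$ equal to $g(t)$ outside $\Omega$.

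If also $\partial_D\Omega=\partial\Omega$ and $K_{\rm in}=\emptyset$, then (1.1) shows that $\mathcal H(K(t))$ is either zero or at least $c$. Thus cracks appear with positive area in every evolution. Compare [CGP] for planar cracks with boundedly many components.

Both theorems use the following inequality. A *rigid motion* is an affine map with skew-symmetric gradient.

**Theorem 4 (piecewise Korn–Poincaré inequality).** Let $D\subset\mathbb R^n$, $n\ge2$, be a bounded Lipschitz domain. There is $C=C(D)$ with the following property. Suppose $0<\theta\le\frac12$, $u\in GSBD^2(D)$ and $\int_D|e(u)|^2+\mathcal H(J_u)\le1/\theta$. Then there are a partition of $D$ into at most $C\theta^{-2n}$ sets $D_j$ of finite perimeter and rigid motions $a_j$ such that
$$\mathcal H\Big(D\cap\bigcup_j\partial^*D_j\setminus J_u\Big)\le\theta,\qquad
\Big|\Big\{\big|u-\sum_ja_j1_{D_j}\big|>e^{C\log^2(1/\theta)}\Big\}\Big|\le\theta .$$

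We do not obtain the scale-invariant density bound that [BG] prove in their setting, and we need smoother data than they do. Our proofs use linearity and do not cover the nonlinear energies of [KMM].

## 2. Tools

We use the standard properties of $GSBD^2$ from [DM]. It is a vector space, stable under multiplication by indicators of sets of finite perimeter and under extension by zero from Lipschitz domains. Jump sets are countably rectifiable, $e(u)=e(v)$ a.e. on $\{u=v\}$, and traces exist as one-sided approximate limits. If $A_\rho$ are concentric balls or cubes, then for a.e. $\rho$ the function $u1_{A_\rho}$ jumps on $\partial A_\rho$ only where $u\ne0$.

We quote two theorems, for a bounded Lipschitz domain $D$.

**Sobolev replacement** [CCS]. Let $1<p<\infty$ and $u\in GSBD^p(D)$. There are $v\in W^{1,p}(D)$ and $\omega\subset D$ with
$$v=u\text{ outside }\omega,\qquad|\omega|\le C\mathcal H(J_u)^{n/(n-1)},\qquad\|e(v)\|_{L^p}\le C\|e(u)\|_{L^p}.$$
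The constant $C=C(D,p)$ is invariant under scaling of $D$.

**Compactness** [CC1]. Suppose $\int_D|e(u_k)|^2+\mathcal H(J_{u_k})$ is bounded. Along a subsequence, $A_\infty=\{|u_k|\to\infty\}$ has finite perimeter, and there is $u\in GSBD^2(D)$, vanishing on $A_\infty$, such that $u_k\to u$ a.e. and $e(u_k)\rightharpoonup e(u)$ in $L^2$, both on $D\setminus A_\infty$.

### Local rigid motions

For a nonzero affine map $a$ and a ball or cube $R$,
$$|\{x\in R:|a(x)|\le t\sup\nolimits_R|a|\}|\le Ct|R|.\tag{2.1}$$
In particular, $\sup_R|a|$ is controlled by the mean of $|a|$ on any subset of $R$ of at least half its measure.

For a cube $R$ of side $s$, put
$$\operatorname{osc}(R)=s\Big(|R|^{-1}\int_R|e(u)|^{3/2}\Big)^{2/3}.$$
Sobolev replacement and the classical Korn–Poincaré inequality give a rigid motion $a_R$ and a set $\omega_R$ with
$$|\omega_R|\le C\mathcal H(J_u\cap R)^{n/(n-1)},\qquad\int_{R\setminus\omega_R}|u-a_R|\le C|R|\operatorname{osc}(R).\tag{2.2}$$
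Hence for each $\kappa\ge1$ there is $c(\kappa)>0$ such that, if $\mathcal H(J_u\cap R)\le c(\kappa)s^{n-1}$ and $R'\subset R$ is a cube of side at least $s/\kappa$, then
$$|\omega_R\cup\omega_{R'}|\le|R'|/4,\qquad\sup\nolimits_R|a_R-a_{R'}|\le C(\kappa)\operatorname{osc}(R).\tag{2.3}$$

Suppose $u$ has approximate limit $u(x)$ at $x$, relative to its domain. If cubes $R_k\subset B_{Cs_k}(x)$ in that domain have sides $s_k\to0$, with $|\omega_{R_k}|\le|R_k|/4$ and $\operatorname{osc}(R_k)\to0$, then (2.1) and (2.2) give
$$\sup\nolimits_{R_k}|a_{R_k}-u(x)|\to0.\tag{2.4}$$

### A trace estimate

Let $B$ be a ball or cube in which $\partial\Omega$ is a Lipschitz graph. If $B'\Subset B$ and $F\subset B$ has finite perimeter, then
$$\mathcal H\big(B'\cap\partial^*(F\cap\Omega)\setminus\partial^*F\big)\le C\mathcal H(B\cap\partial^*F\setminus\overline\Omega)+\frac{C|F\setminus\Omega|}{\operatorname{dist}(B',\partial B)}.\tag{2.5}$$
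Indeed, almost every point counted on the left lies on $\partial\Omega$, and the outer trace of $1_F$ equals one there. Apply the $BV$ trace inequality outside $\Omega$ to $1_F$ times a cutoff.

### Stable states

Call $u\in g+V$ *stable for* $K$ if $J_u\subset K$ and
$$\|e(u)\|^2\le\|e(u-\varphi)\|^2+\mathcal H(J_\varphi\setminus K)\qquad(\varphi\in V).$$
This is (E2). Optimizing over multiples of $\varphi$ gives
$$|\langle e(u),e(\varphi)\rangle|\le\|e(\varphi)\|\,\mathcal H(J_\varphi\setminus K)^{1/2}.\tag{2.6}$$

Let $P_K$ be the orthogonal projection onto the closure of $\{e(\varphi):\varphi\in V,\ J_\varphi\subset K\}$. By (2.6), $e(u)=(I-P_K)e(g)$. If also $u'\in g'+V$ is stable for $K'\supset K$, then
$$\begin{gathered}e(u)-e(u')=(P_{K'}-P_K)e(g)+(I-P_{K'})e(g-g'),\\ \|(P_{K'}-P_K)e(g)\|^2\le\mathcal H(K'\setminus K).\end{gathered}\tag{2.7}$$
The inequality follows by testing the stability of $u$ with all $\varphi$ whose jump lies in $K'$.

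## 3. Proof of Theorem 4

Along a curve avoiding the crack, the local rigid motion can change greatly at narrow necks, which act as hinges. However, a rigid motion is small relative to its gradient only near a set of codimension two. We build a weight of small integral such that curves of small weighted length avoid these sets and meet few necks.

**Step 1: dense cubes.** Extend $u$ by zero and put $\lambda=\mathcal H\llcorner(J_u\cup\partial D)+|e(u)|^2dx$. Its mass is at most $C/\theta$.

We use half-open dyadic cubes. Those of level $k$ have side $s_k=2^{-k}$. Let $R_k(x)$ be the one containing $x$, and write $a_k^x=a_{R_k(x)}$. For a rigid motion $b$, put $\|b\|_{k,x}=|b(x)|+s_k|\nabla b|$, using the operator norm.

Call a level-$k$ cube $R$ *dense* if $\lambda(7R)>c_0s_k^{n-1}$, where $c_0=c(14)$. Let $Z_k$ be the union of the dense cubes of all levels $\ge k$. If $R_k(x)$ is not dense, (2.3) in $7R_k(x)$ gives
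$$\|a_k^x-a_l^y\|_{k,x}\le Cs_k^{1/2}\qquad(|x-y|\le2s_k,\ l\in\{k,k+1\}).\tag{3.1}$$
Summing over scales and using (2.4), we obtain
$$|u(x)-a_k^x(x)|\le Cs_k^{1/2}\quad\text{for a.e. }x\notin Z_k.\tag{3.2}$$

Say that a set has *$k$-content at most $\alpha$* if it is covered by balls $B_j$ of radii $r_j\le s_k$ with $\sum r_j^{n-1}\le\alpha$. The associated weight $\sum r_j^{-1}1_{2B_j}$ has Lebesgue integral at most $C\alpha$. Its integral along any curve of length at least $s_k$ that meets the set is at least one.

By Vitali's lemma, $Z_k$ has $k$-content at most $C/\theta$. Let $\varrho_k$ be the associated weight. In particular $|Z_k|\le Cs_k/\theta$. Fix $k_0\ge1$ with $s_{k_0}$ comparable to $\theta^2$ and $|Z_{k_0}|\le\theta$. For a large constant $C_1$, set
$$M=C_1\theta^{-2n-2},\qquad m_k=Mk^2.$$

**Step 2: the weight.** For each dense cube of level $k\ge k_0$, let $B$ be the concentric ball of radius $3m_ks_k$. For each pair of level-$k$ cubes $R',R''$ meeting $B$, consider
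$$\{x\in B:|b(x)|<m_k^{-3n}s_k|\nabla b|\},\qquad b=a_{R'}-a_{R''}.$$
A nonzero skew matrix acts on some invariant plane as a rotation multiplied by its norm. This set therefore lies within distance $m_k^{-3n}s_k$ of an affine $(n-2)$-plane, and has $k$-content at most $Cm_k^{-2n-2}s_k^{n-1}$. There are at most $C\theta^{-1}s_k^{1-n}m_k^{2n}$ such sets at level $k$. Their union $Y_1$ over all levels thus has $k_0$-content at most $C/(\theta M)$.

Choose a compact $F\subset J_u$ and a number $L$ such that
$$\lambda'=\mathcal H\llcorner(J_u\setminus F)+|e(u)|^21_{\{|e(u)|>L\}}dx$$
has mass at most $1/M$. Let $Y_2$ be the union of the cubes $R$ of levels $k\ge k_0$ with $\lambda'(7R)>\frac12c_0s_k^{n-1}$. It has $k_0$-content at most $C/M$. Since $\lambda-\lambda'\le L^2dx$ on $D\setminus F$, every compact subset of $D\setminus(F\cup Y_2)$ misses $Z_k$ for large $k$.

Let $\varrho_Y$ be the weight associated with $Y_1\cup Y_2$, and put
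$$\varrho=M^{-1}1_D+\varrho_Y+\sum_{k\ge k_0}m_k^{-1}\varrho_k.$$
Then $\int\varrho\le C/(\theta M)$.

**Step 3: curves of small weighted length.**

*Claim.* If a polygonal curve $\gamma$ in $D\setminus F$ has endpoints $x,y\notin Z_{k_0}$ and $\int_\gamma\varrho<1$, then
$$\sup\nolimits_D|a_{k_0}^x-a_{k_0}^y|\le e^{C\log^2M}.$$

If the length of $\gamma$ is below $s_{k_0}$, this follows from (3.1). Otherwise $\gamma$ misses $Y_1\cup Y_2$ and has length less than $M$. Parametrize it by arclength. Divide the parameter interval equally and then bisect repeatedly, so that the closed intervals of level $k\ge k_0$ have length in $[s_k,2s_k]$.

Call a level-$k$ interval *bad* if its image meets $Z_k$. There are fewer than $m_k$ bad intervals, and none for large $k$. A *gap* of level $k$ is a connected component of their union. The endpoints of such a gap are mapped outside $Z_k$. Each gap of level $k+1$ lies in a unique gap of level $k$, its parent. The gaps, labelled by level, thus form a finite forest.

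For a gap $I=[t,t']$ of level $k$, write $m_I=m_k$, $s_I=s_k$, and
$$b_I=a_k^{\gamma(t')}-a_k^{\gamma(t)},\qquad\Phi(I)=\max_{z\in\gamma(I)}\|b_I\|_{k,z}.$$
Pass to level $k+1$ at both endpoints, and telescope over the at most $2m_k$ intervals of that level in $I$. By (3.1),
$$b_I=r_I+\sum_{I'\text{ child of }I}b_{I'},\qquad\max_{\gamma(I)}|r_I|\le Cm_I^2s_I^{1/2}.\tag{3.3}$$

We also have
$$\Phi(I)\le m_I^C\big(|b_I(z)|+s_I^{1/2}\big)\quad\text{for every }z\in\gamma(I).\tag{3.4}$$
If $\gamma(I)$ meets a dense cube of level $k$, this holds because $z\notin Y_1$. If it meets none, it follows by telescoping (3.1) at level $k$.

Applying (3.4) at every level would lose too much. We instead use a heavy-path decomposition, as in [ST]. Let $w(I)=\sum m_J^{-2}$, summed over $I$ and its descendants $J$. Then $w(I)\le\sum_km_k^{-1}\le1$. For each gap that has children, select one child of largest weight, and call the others *side children*. A side child has at most half the weight of its parent. Consequently the path from a root to $J$ contains at most $2\log_2m_J$ side children.

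Starting at $I$, follow the selected children down to a leaf. Call this path $\pi(I)$, and take $z$ in the image of that leaf. Expand (3.3) along $\pi(I)$ and evaluate at $z$. If $I'$ is a side child of a member of $\pi(I)$, then $z$ lies in the image of its parent, so $|b_{I'}(z)|\le Cm_{I'}\Phi(I')$. By (3.4),
$$\Phi(I)\le\sum_{J\in\pi(I)}m_J^Cs_J^{1/2}+\sum_{I'}m_{I'}^C\Phi(I'),$$
where the last sum runs over those side children.

Iterate this inequality. Each descendant $J$ appears once, with one additional factor at most $m_J^C$ for each side child on the way to it. Therefore
$$\Phi(I)\le\sum_{k\ge k_0}m_k\cdot m_k^{C(1+2\log_2m_k)}2^{-k/2}\le e^{C\log^2M},$$
using $\log^2m_k\le2\log^2M+8\log^2k$.

Finally, telescope at level $k_0$ over the gaps and the remaining intervals. There are at most $M/s_{k_0}$ terms, and passing from a local norm to the supremum on $D$ costs a factor $C/s_{k_0}$. This proves the claim.

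**Step 4: the partition.** For each level-$k_0$ cube $R$ such that $G_R=(R\cap D)\setminus(F\cup Z_{k_0})$ is nonempty, define on $D\setminus F$
$$f_R(x)=\min\Big\{1,\ \inf_\gamma\int_\gamma\varrho\Big\},$$
over polygonal curves in $D\setminus F$ from $G_R$ to $x$. Its strict sublevel sets are countable unions of projections of Borel sets, so it is Lebesgue measurable. On segments in $D\setminus F$ we have $|f_R(x)-f_R(y)|\le\int_{[x,y]}\varrho$. Hence $f_R\in W^{1,1}(D\setminus F)$ and $|\nabla f_R|\le C\varrho$.

By the coarea formula, some set $E_R=\{f_R<t\}$ with $0<t<1$ has perimeter at most $C/(\theta M)$ in $D\setminus F$. It has finite perimeter in $D$ because $\mathcal H(F)<\infty$, and it contains $G_R$. The claim and (3.2) give $|u-a_R|\le e^{C\log^2M}$ a.e. on $E_R\setminus Z_{k_0}$.

There are at most $C\theta^{-2n}$ sets $E_R$. Make them disjoint by taking successive differences. Add the remainder, which lies in $Z_{k_0}\cup F$, as one more piece. The boundaries outside $F$ have total measure at most $C\theta^{-2n-1}/M\le\theta$ if $C_1$ is large. Since $|Z_{k_0}|\le\theta$, the theorem follows. ∎

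## 4. Jump transfer and proof of Theorem 1

We follow the strategy of [FL], with Theorem 4 in place of the coarea formula for the displacement.

Let $K_k$ be cracks of bounded measure and let $\Sigma$ be countably rectifiable. At a point $x\in\Sigma$, the approximate tangent plane divides $B=B_r(x)$ into half-balls $B^\pm$. Say that $\Sigma$ is *cut by* $(K_k)$ if, at $\mathcal H$-a.e. $x\in\Sigma$,
$$\lim_{r\to0}\limsup_{k\to\infty}\inf_{E\subset B}\Big(\frac{\mathcal H(B\cap\partial^*E\setminus K_k)}{r^{n-1}}+\frac{|E\triangle B^-|}{r^n}\Big)=0,$$
where $E$ ranges over sets of finite perimeter.

This property does not depend on the orientation. It is preserved by subsequences, by enlarging the $K_k$, and by countable unions of sets $\Sigma$. A crack contained in all the $K_k$ is cut by them: take for $E$ one side of a $C^1$ hypersurface in which the crack has density one at $x$.

**Lemma 5.** Let $u_k\in GSBD^2(\Omega')$ have strains bounded in $L^2$ and $J_{u_k}\subset K_k$. Let $u$ be a limit given by the compactness theorem. Along a subsequence, $J_u$ is cut by $(K_k)$.

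*Proof.* We may assume $\mathcal H\llcorner K_k+|e(u_k)|^2dx\overset*\rightharpoonup\lambda$. At a.e. $x\in J_u$, the ratio $r^{1-n}\lambda(\overline B_r(x))$ stays bounded as $r\to0$. Moreover, either $A_\infty$ has density zero at $x$, or $x\in\partial^*A_\infty$ with the same tangent plane. Choose the orientation so that $A_\infty$ has density zero on the minus side.

Let $u^\pm$ be the traces at $x$ and $d=|u^+-u^-|>0$. For each $\delta>0$, the sets
$$B^-\cap\{|u_k-u^-|>\delta\},\qquad B^+\cap\{|u_k-u^-|<d/2\}$$
have measure $o(r^n)$ when first $k\to\infty$ and then $r\to0$.

Fix a small $\theta$ and apply Theorem 4 to $r^{-1/2}u_k(x+r\,\cdot)$. We obtain at most $C\theta^{-2n}$ pieces of $B$, with boundary of measure at most $\theta r^{n-1}$ in $B\setminus K_k$. On these pieces $|u_k-a_j|\le C(\theta)r^{1/2}$, outside a set of measure at most $\theta r^n$.

Let $E$ be the union of the pieces with $\sup_B|a_j-u^-|\le d/4$. Then $|E\cap B^+|\le(\theta+o(1))r^n$. Applying (2.1) to $a_j-u^-$ for the other pieces gives
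$$|B^-\setminus E|\le\big(\theta+C\theta^{-2n}\delta/d+o(1)\big)r^n.$$
Let $\delta\to0$ and then $\theta\to0$. ∎

**Lemma 6.** If $\Sigma$ is cut by $(K_k)$, then $\mathcal H(\Sigma)\le\liminf_k\mathcal H(K_k)$. Moreover, for every $\varphi\in V$ there are $\varphi_k\in V$ with
$$e(\varphi_k)\to e(\varphi)\text{ in }L^2,\qquad\limsup_k\mathcal H(J_{\varphi_k}\setminus K_k)\le\mathcal H(J_\varphi\setminus\Sigma).$$

*Proof.* By lower semicontinuity of perimeter, a set close in measure to a half-ball has relative perimeter at least almost that of the equatorial disc. The first assertion follows by a Vitali covering of each subset of $\Sigma$ of finite measure.

For the second, fix a small $\delta>0$. At a.e. $x\in J_\varphi\cap\Sigma$, all sufficiently small balls $B=B_r(x)\Subset\Omega'$ have the following properties.

1. $\mathcal H(J_\varphi\cap B)\ge cr^{n-1}$ and $\mathcal H(J_\varphi\cap\overline B\setminus B_{(1-2\delta)r}(x))\le C\delta r^{n-1}$.
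2. For large $k$ there is $E_k\subset B$ with $\mathcal H(B\cap\partial^*E_k\setminus K_k)\le\delta^2r^{n-1}$ and $|E_k\triangle B^-|\le\delta^2r^n$.
3. There are $\varphi^\pm\in H^1(B)$ with $\|e(\varphi^\pm)\|_B\le C\|e(\varphi)\|_B$ and $|B^\pm\cap\{\varphi^\pm\ne\varphi\}|\le\delta^2r^n$.
4. Either $B\subset\Omega$, or $x\in\partial\Omega$ and, with a suitable orientation, $|(B\cap\Omega)\triangle B^-|\le\delta^2r^n$.

To obtain (3), take a slightly smaller homothetic copy of $B^\pm$ compactly contained in it. There $J_\varphi$ has measure $o(r^{n-1})$. Apply Sobolev replacement, and extend the result using Korn's inequality. By scale invariance, $C$ does not depend on $\delta$.

In an interior ball put $\psi_k=\varphi^-1_{E_k}+\varphi^+1_{B\setminus E_k}$. In a boundary ball put $\psi_k=\varphi^-1_{E_k\cap\Omega}$. In both cases $|\{\psi_k\ne\varphi\}|\le C\delta^2r^n$. By (2) and (2.5),
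$$\mathcal H(B_{(1-\delta)r}(x)\cap J_{\psi_k}\setminus K_k)\le C\delta r^{n-1}.$$
By Fubini's theorem, we can replace $\varphi$ by $\psi_k$ inside a sphere of radius between $(1-2\delta)r$ and $(1-\delta)r$, creating a jump of measure at most $C\delta r^{n-1}$ on that sphere.

Do this in finitely many disjoint balls of radii at most $\delta$ that cover $J_\varphi\cap\Sigma$ up to measure $\delta$. By (1), $\sum r^{n-1}\le C\mathcal H(J_\varphi)$. The resulting $\varphi_k\in V$ therefore satisfy, for large $k$,
$$\mathcal H(J_{\varphi_k}\setminus K_k)\le\mathcal H(J_\varphi\setminus\Sigma)+C\delta,\qquad\|e(\varphi_k-\varphi)\|\le C\|e(\varphi)\|_{\bigcup B},$$
and $|\bigcup B|\le C\delta$. A diagonal argument concludes. ∎

**Proof of Theorem 1.** Write $G=e(g)$. For a crack $K$, the functional $\|e(v)\|^2+\mathcal H(K\cup J_v)$ has a minimizer in $g(t)+V$. Indeed, if $v$ is a limit of a minimizing sequence $v_k$, then $K\cup J_v$ is cut by $(K\cup J_{v_k})$ along a subsequence, and Lemma 6 applies. In the same way, $\|e(v)\|$ has a minimizer under the constraint $J_v\subset K$.

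*Discrete evolutions.* At the times $iT/k$, successively minimize the first functional and add the new jump set to the crack, starting from $K_{\rm in}$. Use the same minimizer at time zero for all $k$. Let $u^k,K^k,g^k$ be the right-continuous piecewise constant interpolations.

Each $u^k(t)$ is stable for $K^k(t)$, so $\|e(u^k(t))\|\le\max\|G\|$. Testing each step with the previous displacement plus the increment of $g$ gives
$$\mathcal E^k(T)\le\mathcal E^k(0)+2\int_0^T\langle e(u^k),\dot G\rangle\,dt+o(1).\tag{4.1}$$
The increasing functions $t\mapsto\mathcal H(K^k(t))$ are thus uniformly bounded. By Helly's theorem we may assume they converge pointwise.

*The limit.* Fix a countable dense set $\mathcal T\subset[0,T]$ containing $0$ and $T$. Along a diagonal subsequence, compactness and Lemma 5 give limits $u(t)\in g(t)+V$ for $t\in\mathcal T$. For all $t$, put
$$K(t)=K_{\rm in}\cup\bigcup_{s\in\mathcal T,\ s\le t}J_{u(s)}.$$
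This set is cut by $(K^k(t))$, so it has finite measure. For $t\in\mathcal T$ and $\varphi\in V$, discrete stability and Lemma 6 give
$$\|e(u(t))\|^2\le\liminf_k\|e(u^k(t))\|^2\le\limsup_k\|e(u^k(t))\|^2\le\|G(t)+e(\varphi)\|^2+\mathcal H(J_\varphi\setminus K(t)).$$
This proves (E2) on $\mathcal T$. Taking $\varphi=u(t)-g(t)$ shows that the norms converge. Since $e(u(t))$ vanishes on $A_\infty$, the strains converge strongly in $L^2(\Omega)$.

For $t\notin\mathcal T$, let $u(t)$ minimize $\|e(v)\|$ in $g(t)+V$ subject to $J_v\subset K(t)$. For $s<t$ in $\mathcal T$ we have $\|e(u(t))\|\le\|e(u(s))\|+\|G(t)-G(s)\|$. Letting $s\uparrow t$ in the stability inequality at $s$ proves (E2) at $t$.

*Energy balance.* By (2.7), $t\mapsto e(u(t))$ is continuous outside a countable set. Applying (2.7) also to the discrete evolutions shows that $e(u^k(t))\to e(u(t))$ outside a countable set. Hence (4.1) and Lemma 6 give "$\le$" in (E3) at time $T$.

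Conversely, test (E2) at time $s<t$ with $u(t)+g(s)-g(t)$. This gives
$$\mathcal E(t)-\mathcal E(s)\ge2\int_s^t\langle e(u(t)),\dot G(\sigma)\rangle\,d\sigma-\|G(t)-G(s)\|^2.$$
Summing over fine partitions and using dominated convergence gives "$\ge$" in the energy balance on every subinterval. Together, the two inequalities imply (E3). ∎

## 5. Removing a small crack one increment at a time

From now on $n\in\{2,3\}$ and $Q_\rho=(-\rho,\rho)^n$. The rescaling $u\mapsto r^{-1/2}u(x_0+r\,\cdot)$ divides both energy terms by $r^{n-1}$, so it preserves stability. After rescaling and rotating, suppose that $Q_4\Subset\Omega'$ and that one of the following holds.

- **(I)** $Q_4\subset\Omega$. The boundary data then play no role, and we treat them as zero.
- **(B)** $\Omega\cap Q_4=\{x\in Q_4:x_n>f(x')\}$, with $f(0)=0$ and $|\nabla f|\le1/20$. All derivatives of positive order of $f$ and of the boundary data obey fixed bounds.

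Constants in this section depend only on $\mathbb C$ and these bounds. A *test function* is an element of $V$ with compact support in $Q_4$.

**Proposition 7.** Let $K_0\subset\dots\subset K_N$ be cracks with $\mathcal H(K_N\cap Q_4)\le\varepsilon$, where $\varepsilon$ is small and $N\le\varepsilon^{-2}$. Let $u_i$ be stable for $K_i$, $1\le i\le N$. Put
$$\operatorname{cost}_i(\varphi)=\|e(\varphi)\|^2+\mathcal H(J_\varphi\setminus K_i)+\mathcal H(Q_1\cap J_{u_i-\varphi}\setminus K_{i-1}).$$
Then there are test functions $\varphi_i$ with
$$\sum_{i=1}^N\operatorname{cost}_i(\varphi_i)\le C\big(\varepsilon^{7/6}+N\varepsilon^{25/12}\big).$$

What matters is that $7/6>1$ and $25/12>2$. We will show that, up to a very small error, all the $u_i$ are driven by the same few linear functionals. A determinant then bounds the total cost.

### Approximation by an uncracked solution

**Lemma 8.** Let $u\in g+V$ be stable for $K$, with $\mathcal H(K\cap Q_4)\le\varepsilon$ small. There is $p\in H^1(Q_2)$, equal to $g$ outside $\Omega$, with $\operatorname{div}\mathbb Ce(p)=0$ in $Q_2\cap\Omega$ and $\|e(p)\|_{C^m(Q_2\cap\Omega)}\le C_m$ for all $m$, such that
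$$\|e(u-p)\|_{L^2(Q_2)}\le C\varepsilon^{2/3},\qquad\|e(u-p)\|_{L^{4/3}(Q_2)}\le C\varepsilon^{25/24}.$$
There is also a test function $\varphi$, equal to $u-p$ in $Q_1$, with $\|e(\varphi)\|^2+\mathcal H(J_\varphi\setminus K)\le C\varepsilon^{4/3}$.

*Proof.* Testing (2.6) with $u1_{\Omega\cap Q_3}$ gives $\|e(u)\|_{\Omega\cap Q_3}\le C$. Testing with smooth functions gives $\operatorname{div}\mathbb Ce(u)=0$ in $\Omega$.

We describe an improvement step for fixed radii $2\le R_3<R_2<R_1<R_0\le3$. Suppose $p\in H^1(Q_{R_0})$ equals $g$ outside $\Omega$ and $\|e(u-p)\|_{Q_{R_0}}\le\delta\le C$. Sobolev replacement for $u-p$ gives
$$u=v+y,\qquad v\in H^1(Q_{R_0}),\qquad|\{y\ne0\}|\le C\varepsilon^{3/2},\qquad\|e(y)\|_{L^2}\le C\delta.$$

In case (B) we may assume $y=0$ outside $\Omega$. Indeed, $y$ is Sobolev in $Q_{R_0}\setminus\overline\Omega$ and vanishes on most of it, so its $H^1$ norm there is at most $C\delta$ by Korn's inequality. Extend this restriction by reflection across the graph, with a cutoff at vertical distance one, and move the extension from $y$ to $v$. The displayed bounds persist.

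Take a uniformly smooth domain $D$ with $Q_{R_1}\cap\Omega\subset D\subset Q_{R_0}\cap\Omega$. Solve $\operatorname{div}\mathbb Ce(\zeta)=-\operatorname{div}\mathbb Ce(y)$ in $H_0^1(D)$, and extend $\zeta$ by zero. Put $p'=v-\zeta$ and $z=u-p'=\zeta+y$. The classical $L^q$ estimates for constant-coefficient elliptic systems and Hölder's inequality give
$$\|\zeta\|_{H^1}\le C\delta,\qquad\|e(z)\|_{L^{4/3}}\le C\|e(y)\|_{L^{4/3}}\le C\varepsilon^{3/8}\delta.\tag{5.1}$$
The function $p'$ solves the homogeneous system in $D$ and has bounded energy. So $e(p')$ is bounded in every $C^m(Q_{R_2}\cap\Omega)$.

Let $\chi$ be the average of $1_{Q_\rho}$ over $R_3<\rho<R_2$. Since $\langle e(z),e(\chi\zeta)\rangle=0$,
$$\langle\chi e(z),e(z)\rangle\le|\langle\chi e(u),e(y)\rangle|+|\langle\chi e(p'),e(y)\rangle|+C\|e(z)\|_{L^{4/3}}\|\zeta\|_{L^4}.$$
Averaging (2.6) for $y1_{Q_\rho}$ bounds the first term by $C\delta|\{y\ne0\}|^{1/2}$. The second has the same bound because $e(p')$ is bounded. Hence
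$$\|e(u-p')\|_{Q_{R_3}}^2\le C(\varepsilon^{3/4}\delta+\varepsilon^{3/8}\delta^2).$$

Thus a bound $\delta=C\varepsilon^\alpha$ improves to the exponent $\min\{\frac38+\frac\alpha2,\frac3{16}+\alpha\}$. Starting from $p=g$ and $\alpha=0$, five steps give $\frac3{16},\frac38,\frac9{16},\frac{21}{32},\frac{45}{64}$. The last exceeds $\frac23$. A sixth step, with $\delta=C\varepsilon^{2/3}$, gives both estimates, the second by (5.1). In this step take $\varphi=\chi\zeta+y1_{Q_\rho}$, with $\rho$ chosen by Fubini's theorem. ∎

### An extension with few obstructions

**Lemma 9.** Let $U=Q_\rho$, $1<\rho<3/2$, and let $K^*\subset U$ satisfy
$$\mathcal H\big(K^*\cap\{\operatorname{dist}(\cdot,\partial U)\le s\}\big)\le C\varepsilon s\qquad(s>0).\tag{5.2}$$
Let $X$ be the space of $z\in GSBD^2(U)$ that vanish outside $\Omega$ and have $J_z\subset K^*$. For small $\varepsilon$, there are a set $S'\subset\partial U$ with $\mathcal H(S')\le C\varepsilon^{25/12}$ and linear maps
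$$\mathsf E:X\to H_0^1(Q_2\cap\Omega),\qquad\ell^0:X\to\mathbb R^{d_0},\qquad d_0\le C\varepsilon^{-1/12},$$
such that:

1. The traces of $z$ and $\mathsf Ez$ agree a.e. on $\partial U\setminus S'$.
2. $\|e(\mathsf Ez)\|\le C(\|e(z)\|_U+|\ell^0z|)$.
3. If $|z|\le\Lambda$ outside a set of measure at most $\varepsilon^{10}$, then $|\ell^0z|\le C\varepsilon^{-1}(\Lambda+\|e(z)\|_U)$.

*Proof.* Put $h=\varepsilon^{13/12}$ and $\mu=\mathcal H\llcorner K^*$. We fix a large constant $\kappa$ and then small constants $c_*,s_*$. Define the closed set
$$F=\{x\in\partial U:\mu(B_r(x))\le c_*r^{n-1}\text{ for all }r\le h\},$$
and let $S'=\partial U\setminus F$. Vitali's lemma and (5.2) give $\mathcal H(S')\le C\varepsilon h$.

*Whitney cubes.* Take the dyadic Whitney cubes $W$ of $\mathbb R^n\setminus F$, with sides $s_W$, nearest points $x_W\in F$ and the usual partition of unity $\chi_W$. Touching cubes are called neighbours. For $s_W\le s_*$, choose two cubes in $U$:

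- $W^*$, of side $s_W$, with $x_W$ in its closure;
- $\widehat W$, of side $2\kappa s_W$, containing $U\cap B_{\kappa s_W}(x_W)$.

For large $\kappa$, $\widehat W$ contains the starred cubes of $W$ and of its neighbours. If $\operatorname{spt}\chi_W\not\subset\Omega$, it also contains a cube of side $s_W$ outside $\Omega$. To find one, move down from $x_W$ by $\kappa s_W/2$. If $x_W$ has height below $-3/4$, take $W^*$ itself.

Call $W$ *regular* if $s_W\le s_*$ and $\mu(\widehat W)\le c_*(4\kappa s_W)^{n-1}$. All cubes with $4\kappa s_W\le h$ are regular. The cubes $\widehat W$ of a given size have bounded overlap. So by (5.2), at most $C\varepsilon s^{2-n}\le C\varepsilon/s$ cubes of side $s\le s_*$ are irregular. The family $\mathcal W$ of regular cubes with an irregular neighbour therefore has at most $C(1+\varepsilon/h)\le C\varepsilon^{-1/12}$ members.

*A linear choice of rigid motions.* Let $W$ be regular. Remove from $W^*$ every dyadic subcube $R$ with $\mu(R)>c(2)\operatorname{side}(R)^{n-1}$. The remaining set $G_W$ does not depend on $z$. The removed volume is at most $s_W\mu(W^*)/c(2)\le|W^*|/2$.

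For a.e. $x\in G_W$, (2.3) and (2.4) give $|z(x)-a_{W^*}(x)|\le C\sum_{R\ni x}\operatorname{osc}(R)$, summed over the dyadic subcubes of $W^*$. Integrating and using Jensen's inequality in each generation,
$$\int_{G_W}|z-a_{W^*}|\le C|W^*|\operatorname{osc}(W^*).$$
Let $\alpha_W(z)$ be the rigid motion such that $z-\alpha_W(z)$ integrates to zero on $G_W$ against every rigid motion. It is linear in $z$. By (2.1),
$$\sup\nolimits_{W^*}|\alpha_W(z)-a_{W^*}|\le C\operatorname{osc}(W^*).\tag{5.3}$$

Let $\ell^0z=(\alpha_W(z))_{W\in\mathcal W}$, with $|\ell^0z|^2=\sum_{\mathcal W}|W^*|^{-1}\int_{W^*}|\alpha_W(z)|^2$. Cubes in $\mathcal W$ have side at least $ch$, so their volume is much larger than $\varepsilon^{10}$. For $z$ as in (3), estimates (2.1), (2.2) and (5.3) give $\sup_{W^*}|\alpha_W(z)|\le C(\Lambda+h^{-1/2}\|e(z)\|_U)$. This proves (3).

*The extension.* Put $\beta_W=\alpha_W(z)$ if $W$ is regular and $\operatorname{spt}\chi_W\subset\Omega$. Otherwise put $\beta_W=0$. Define $\mathsf Ez=\sum_W\chi_W\beta_W$.

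For regular $W$, (2.3) and (5.3) give
$$\sup\nolimits_{\widehat W}|\beta_W-a_{\widehat W}|\le C\operatorname{osc}(\widehat W).\tag{5.4}$$
When $\operatorname{spt}\chi_W\not\subset\Omega$, we use here the subcube of $\widehat W$ on which $z=0$.

For regular neighbours it follows that $\sup_W|\beta_W-\beta_{W'}|\le C(\operatorname{osc}(\widehat W)+\operatorname{osc}(\widehat{W'}))$. If exactly one of two neighbours is regular, the difference is controlled by its component of $\ell^0z$. On $W$, the strain $e(\mathsf Ez)$ is the symmetric part of $\sum_{W'}(\beta_{W'}-\beta_W)\otimes\nabla\chi_{W'}$. Hence
$$\|e(\mathsf Ez)\|^2\le C\sum_{W\text{ regular}}s_W^{n-2}\operatorname{osc}(\widehat W)^2+C|\ell^0z|^2.$$
The sum is at most $C\int\mathcal M(1_U|e(z)|^{3/2})^{4/3}$, where $\mathcal M$ is the Hardy–Littlewood maximal operator. This is at most $C\|e(z)\|_U^2$, proving (2).

By Korn's inequality, $\mathsf Ez$ is $H^1$ on each side of $\partial U$. At $\mathcal H$-a.e. $x\in F$, the inner trace of $z$ exists and $\int_{U\cap B_r(x)}|e(z)|^2=o(r^{n-1})$. By (2.4) and (5.4), $\mathsf Ez$ tends to this trace along the normal at $x$, from both sides. Off $F$ it is smooth. Thus (1) holds and $\mathsf Ez\in H^1(Q_2)$. It vanishes outside $\Omega$ and near $\partial Q_2$, so it belongs to $H_0^1(Q_2\cap\Omega)$. ∎

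### A determinant estimate

The next argument is a variant of the log-determinant potential used in sequential least squares [LW].

**Lemma 10.** Let $X_0\subset\dots\subset X_N$ be finite-dimensional spaces with a common positive semidefinite inner product, and let $\ell:X_N\to\mathbb R^d$ be linear. Let $0<\eta\le\delta$ and $\eta\le1\le\Lambda$. Suppose $y_i\in X_i$ satisfy
$$\|y_i\|\le\delta,\qquad|\ell y_i|\le\Lambda,\qquad|\langle y_i,z\rangle|\le\eta\|z\|+\Lambda|\ell z|\quad(z\in X_i).$$
Put $L=\Lambda^2/\eta^2$ and $H=d\log(2L^2)$. For all but at most $H$ indices $i\ge1$ one can choose $w_i\in y_i+X_{i-1}$ so that
$$\sum_i\big(\|w_i\|^2+|\ell w_i|^2\big)\le8H\delta^2+8N\eta^2.$$

*Proof.* Define quadratic forms on $\mathbb R^d$ by
$$A_i(\xi)=L^{-1}|\xi|^2+\min_{z\in X_i}\big(\|z\|^2+L|\ell z-\xi|^2\big).$$
They satisfy $L^{-1}I\le A_i\le A_{i-1}\le2LI$. Put $t_i=\log(\det A_{i-1}/\det A_i)\ge0$. Then $\sum t_i\le H$, and simultaneous diagonalization gives $A_{i-1}\le e^{t_i}A_i$. Discard the at most $H$ indices with $t_i>1$.

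For any other index, put $\xi=\ell y_i$. Since $A_i(\xi)\le L^{-1}|\xi|^2+\|y_i\|^2\le2\delta^2$, we get
$$A_{i-1}(\xi)\le L^{-1}|\xi|^2+\|y_i\|^2+4t_i\delta^2.$$
Let $z\in X_{i-1}$ attain the minimum defining $A_{i-1}(\xi)$. Put $w_i=y_i-z$ and $q=\|w_i\|^2+L|\ell w_i|^2$. Expanding $\|y_i-w_i\|^2$ gives
$$q\le2\langle y_i,w_i\rangle+4t_i\delta^2\le\tfrac12q+4\eta^2+4t_i\delta^2.$$
Sum over $i$ and use $L\ge1$. ∎

### Proof of Proposition 7

Let $p_i$ be given by Lemma 8. Put $z_i=u_i-p_i$ and $\eta=\varepsilon^{25/24}$.

**Step 1: subtracting large rigid motions.** Apply Theorem 4 to $z_i$ in $Q_2$ with $\theta=\varepsilon^{10}$. Let $q$ be the number of pieces and $\Lambda_0$ the resulting bound.

In case (B), replace by zero every $a_j$ with $\sup_{Q_2}|a_j|\le q\Lambda_0/\theta$, and let $F$ be the union of the other pieces. Since $z_i=0$ outside $\Omega$, (2.1) gives $|F\setminus\Omega|\le C\theta$. By (2.5), multiplying the piecewise rigid function by $1_\Omega$ adds a jump of measure at most $C\theta$ in $Q_{7/4}$.

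In both cases we obtain $b_i$, vanishing outside $\Omega$, with
$$e(b_i)=0,\qquad\mathcal H(Q_{7/4}\cap J_{b_i}\setminus K_i)\le C\varepsilon^{10},\qquad\big|\{|z_i-b_i|>e^{C\log^2(1/\varepsilon)}\}\big|\le\varepsilon^{10}.$$
The set $S=\bigcup_i(Q_{7/4}\cap J_{b_i}\setminus K_i)$ has measure at most $C\varepsilon^8$.

**Step 2: choosing the cube.** For each $i$, at least half of the radii $\rho\in(1,3/2)$ have two properties. First, (5.2) holds for $K^*=(K_N\cup S)\cap Q_\rho$. Second,
$$|\langle e(z_i),e(\psi)\rangle_{Q_2\setminus Q_\rho}|\le C\eta\|e(\psi)\|\qquad(\psi\in H^1_0(Q_2\cap\Omega)).\tag{5.5}$$

The first follows from the weak-type maximal inequality in the variable $\rho$. For the second, recall that $\mathbb Ce(z_i)$ is divergence-free in $Q_2\cap\Omega$. For a.e. $\rho$, the divergence theorem bounds the left side of (5.5) by $C\|e(z_i)\|_{L^{4/3}(\partial Q_\rho)}\|\psi\|_{L^4(\partial Q_\rho)}$. Now use Lemma 8, Chebyshev's inequality and the trace embedding $H^1\to L^4(\partial Q_\rho)$, which holds for $n\le3$.

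By Fubini's theorem, any set of indices has a radius that works for at least half of them. We can therefore split the indices into at most $1+\log_2N$ classes, each with a common cube $U=Q_\rho$. Fix one class.

**Step 3: the functionals.** Apply Lemma 9. For $z\in X$, let $\bar z$ be the test function equal to $z$ in $U$ and to $\mathsf Ez$ elsewhere. Then
$$J_{\bar z}\subset J_z\cup S',\qquad\|e(\bar z)\|\le C(\|e(z)\|_U+|\ell^0z|).\tag{5.6}$$

Let $\Pi$ be the orthogonal projection onto the symmetric matrix fields on $Q_2\cap\Omega$ that are polynomials of degree less than $38$ on each cell of a grid of mesh $\varepsilon^{1/36}$. Its rank is at most $C\varepsilon^{-1/12}$. Taylor's formula gives
$$\|e(p_i)-\Pi e(p_i)\|_{Q_2\cap\Omega}\le C\varepsilon^{38/36}\le C\eta.$$
Define $\ell z=(\ell^0z,\Pi e(\bar z))\in\mathbb R^d$, where $d\le C\varepsilon^{-1/12}$.

For $i$ in the class, let $X_i\subset X$ be spanned by the restrictions of $z_j$ and $b_j$, for $j\le i$ in the class. Define $X_i^-$ in the same way with $j<i$. For $z\in X_i$,
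$$\langle e(z_i),e(z)\rangle_U=\langle e(u_i),e(\bar z)\rangle-\langle e(p_i),e(\bar z)\rangle-\langle e(z_i),e(\mathsf Ez)\rangle_{Q_2\setminus U}.$$
Here $J_{\bar z}\setminus K_i\subset S\cup S'$ has measure at most $C\eta^2$. Estimate the three terms by (2.6), the choice of $\Pi$, and (5.5), respectively. This gives
$$|\langle e(z_i),e(z)\rangle_U|\le C\eta\|e(z)\|_U+C|\ell z|.$$

**Step 4: conclusion.** Put $y_i=z_i-b_i$, which has the same strain as $z_i$. By Step 1, Lemma 9(3) and (5.6), $|\ell y_i|\le e^{C\log^2(1/\varepsilon)}$. Lemma 10 applies to the class, with the inner product $\langle e(\cdot),e(\cdot)\rangle_U$, with $C\eta$ in place of $\eta$, and with
$$\delta=C\varepsilon^{2/3},\qquad H\le C\varepsilon^{-1/12}\log^2(1/\varepsilon).$$
It gives $w_i\in y_i+X_i^-$ for all but $H$ indices.

Discard also the at most $d$ indices for which $\ell b_i$ is not in the span of the earlier $\ell b_j$ of the class. For each remaining index there is $b_i'\in b_i+X_i^-$ with $e(b_i')=0$ and $\ell b_i'=0$. Put $\varphi_i=\overline{w_i+b_i'}$.

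In $U$ we have $u_i-\varphi_i\in p_i+X_i^-$, so its jump there lies in $K_{i-1}\cup S$. By (5.6),
$$\operatorname{cost}_i(\varphi_i)\le C\big(\|e(w_i)\|_U^2+|\ell w_i|^2+\eta^2\big).$$
For discarded indices use the test function of Lemma 8, whose cost is at most $C\varepsilon^{4/3}$. Summing over the classes, the total cost is at most
$$C\varepsilon^{5/4}\log^3(1/\varepsilon)+CN\eta^2\le C(\varepsilon^{7/6}+N\varepsilon^{25/12}).\qquad∎$$

## 6. Proof of Theorem 2

Fix an evolution, a time $t_*$ and a compact set $A\subset O\setminus K_{\rm in}$. Put $\mu=\mu_{t_*}$ and $\tau=10^{-3}$. Constants below do not depend on $t_*$.

**Proposition 11.** There are $r_0\in(0,1]$ and $\varepsilon_0,C>0$ with the following property. Let $B_j$ be finitely many disjoint balls centred in $A\cap\overline\Omega$, of radii $r_j\le r_0$. If $\mu(B_j)\le\varepsilon r_j^{n-1}$ for all $j$, with $\varepsilon\le\varepsilon_0$, then
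$$\sum_j\mu(\tau B_j)\le C\varepsilon^{25/24}\Big(1+\sum_jr_j^{n-1}\Big).\tag{6.1}$$

*Proof.* **Step 1: the evolution almost solves the incremental problems.** Choose $0=t_0\le\dots\le t_N=t_*$ with $\int_{t_{i-1}}^{t_i}\|\dot g\|_{H^3}\le C/N$. Write $u_i=u(t_i)$, $K_i=K(t_i)$, $K_{-1}=K_{\rm in}$ and $G=e(g)$.

For $\varphi\in V$, test (E2) at time $t_{i-1}$ with $u_i-\varphi+g(t_{i-1})-g(t_i)$. With (E3) and Young's inequality this gives
$$\mathcal E(t_i)\le\|e(u_i-\varphi)\|^2+\|e(\varphi)\|^2+\mathcal H(K_{i-1}\cup J_{u_i-\varphi})+R_i,\tag{6.2}$$
where
$$R_i=2\int_{t_{i-1}}^{t_i}\langle e(u(s))-e(u_i),\dot G(s)\rangle\,ds+2\|G(t_i)-G(t_{i-1})\|^2.$$
By the initial condition in (E2), inequality (6.2) also holds for $i=0$ with $R_0=0$.

The operator $e:H^3(\mathbb R^n)\to L^2(\Omega)$ is Hilbert–Schmidt, because point evaluations of $e(g)$ are uniformly bounded functionals on $H^3$ for $n\le3$. The projections $\Delta_i=P_{K_i}-P_{K_{i-1}}$ are mutually orthogonal, so $\sum_i\|\Delta_ie\|_{HS}^2\le C$. For $t_{i-1}\le s\le t_i$, the range of $P_{K_i}-P_{K(s)}$ lies in that of $\Delta_i$. Hence (2.7) gives
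$$R_i\le\frac CN\,\mathcal H(K_i\setminus K_{i-1})^{1/2}\|\Delta_ie\|_{HS}+\frac C{N^2}.$$
By the Cauchy–Schwarz inequality,
$$\sum_iR_i\le C/N.\tag{6.3}$$

By (2.6), $\|e(u_i-\varphi)\|^2\le\|e(u_i)\|^2+2\|e(\varphi)\|^2+\mathcal H(J_\varphi\setminus K_i)$. Inserting this in (6.2) yields, for every Borel set $Y$,
$$\begin{aligned}\mathcal H(Y\cap K_i\setminus K_{i-1})\le{}&3\|e(\varphi)\|^2+2\mathcal H(J_\varphi\setminus K_i)\\&+\mathcal H(Y\cap J_{u_i-\varphi}\setminus K_{i-1})+R_i.\end{aligned}\tag{6.4}$$

**Step 2: removing the increments in all balls at once.** Take $r_0$ so small that the balls lie in a compact subset of $O\setminus K_{\rm in}$. After decreasing $r_0$ further, each $B_j$ contains a copy of $Q_4$ of type (I) or (B) whose $Q_1$ contains $\tau B_j$:

- If the centre is at distance at least $r_j/100$ from $\partial\Omega$, use the same centre and unit length $r_j/1000$.
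- Otherwise, use a nearest boundary point, axes adapted to the normal, and unit length $r_j/10$. This occurs only under assumption (b).

The rescaled data obey uniform bounds.

Let $N=\lceil\varepsilon^{-25/24}\rceil$. Apply Proposition 7 in each cube to $K_{-1}\subset\dots\subset K_N$, with $C\varepsilon$ in place of $\varepsilon$. For each $i$, add the resulting test functions, whose supports are disjoint. Use the sum in (6.4), with $Y$ the union of the copies of $Q_1$. Summing over $i$ and using (6.3),
$$\sum_j\mu(\tau B_j)\le C(\varepsilon^{7/6}+N\varepsilon^{25/12})\sum_jr_j^{n-1}+\frac CN.$$
This implies (6.1). ∎

**The lower bound (1.1).** Apply Proposition 11 to a compact neighbourhood of $A$. For a single ball $B$ of radius $r\le r_0$ it gives
$$\mu(\tau B)\le C\big(r^{1-n}\mu(B)\big)^{25/24}.$$
This also holds when $r^{1-n}\mu(B)>\varepsilon_0$, because $\mu$ is finite.

Let $x\in A$, and let $\rho<\rho'$ be small. Cover $B_\rho(x)\cap\operatorname{spt}\mu$ by at most $C(\rho'-\rho)^{-n}$ balls of radius $\tau(\rho'-\rho)$ centred in that set. Since $n+\frac{25}{24}(n-1)<6$, we obtain
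$$\mu(B_\rho(x))\le C(\rho'-\rho)^{-6}\mu(B_{\rho'}(x))^{25/24}.$$
The numbers $y_k=\mu(B_{(1+2^{-k})r/2}(x))$ thus satisfy $y_{k+1}\le Cr^{-6}2^{6k}y_k^{1+1/24}$. By De Giorgi's iteration lemma, $y_0\le cr^{144}$ forces $y_k\to0$, and hence $\mu(B_{r/2}(x))=0$. This proves (1.1) for small $r$, and then for all $r\le1$ after decreasing $c$.

**Essential closedness.** Call a ball $B$ *doubling* if $\mu(\tau B)\ge\tau^{145}\mu(B)$. By (1.1), each $x\in A\cap\operatorname{spt}\mu$ is the centre of arbitrarily small doubling balls.

Let $\mathcal B_k$ be the family of doubling balls $B$ centred in $A\cap\operatorname{spt}\mu$, of radius $r\le r_0$, with
$$2^{-k-1}<r^{1-n}\mu(B)\le2^{-k}.$$
For large $k$ and a finite disjoint subfamily, (6.1) gives
$$c\,2^{-k}\sum_jr_j^{n-1}\le C2^{-25k/24}\Big(1+\sum_jr_j^{n-1}\Big),$$
so that $\sum_jr_j^{n-1}\le C2^{-k/24}$. By Vitali's lemma, $\bigcup\mathcal B_k$ has $(n-1)$-dimensional Hausdorff content at most $C2^{-k/24}$. These bounds are summable. Hence the points lying in infinitely many of the sets $\bigcup\mathcal B_k$ form an $\mathcal H$-null set.

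This null set contains every $x\in A\cap\operatorname{spt}\mu$ with $r^{1-n}\mu(B_r(x))\to0$. Since $K(t_*)$ has finite measure, this limit holds at $\mathcal H$-a.e. $x\notin K(t_*)$. Therefore $\mathcal H(A\cap\operatorname{spt}\mu\setminus K(t_*))=0$. Exhausting $O\setminus K_{\rm in}$ by compact sets and using $K_{\rm in}\subset K(t_*)$ proves Theorem 2. ∎

**Proof of Corollary 3.** Take an evolution from Theorem 1 and put
$$\Gamma(t)=K_{\rm in}\cup(\Omega'\cap\operatorname{spt}\mu_t).$$
These sets are relatively closed and increasing. By Theorem 2 they agree with $K(t)$ up to null sets, so (E1)–(E3) are unchanged.

Sobolev replacement shows that $u(t)\in H^1_{\rm loc}(\Omega'\setminus\Gamma(t))$. It solves the elasticity system in $\Omega\setminus\Gamma(t)$ with boundary value $g(t)$ on $\partial_D\Omega\setminus\Gamma(t)$, so it is smooth there by elliptic regularity.

Finally, let $(v,\Gamma)$ be a competitor of finite energy. Almost every line in any fixed direction meets $\Gamma$ in finitely many points. The slicing definition of $GSBD$ therefore gives $v\in g(t)+V$ with $J_v\subset\Gamma$. Minimality follows from (E2). ∎

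## References

[BG] J.-F. Babadjian, A. Giacomini, Existence of strong solutions for quasi-static evolution in brittle fracture, *Ann. Sc. Norm. Super. Pisa* 13 (2014), 925–974.

[CCS] F. Cagnetti, A. Chambolle, L. Scardia, Korn and Poincaré–Korn inequalities for functions with a small jump set, *Math. Ann.* 383 (2022), 1179–1216.

[Ch] A. Chambolle, A density result in two-dimensional linearized elasticity, and applications, *Arch. Ration. Mech. Anal.* 167 (2003), 211–233.

[CCI] A. Chambolle, S. Conti, F. Iurlano, Approximation of functions with small jump sets and existence of strong minimizers of Griffith's energy, *J. Math. Pures Appl.* 128 (2019), 119–139.

[CC1] A. Chambolle, V. Crismale, Compactness and lower semicontinuity in GSBD, *J. Eur. Math. Soc.* 23 (2021), 701–719.

[CC2] A. Chambolle, V. Crismale, Existence of strong solutions to the Dirichlet problem for the Griffith energy, *Calc. Var. PDE* 58 (2019), 136.

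[CGP] A. Chambolle, A. Giacomini, M. Ponsiglione, Crack initiation in brittle materials, *Arch. Ration. Mech. Anal.* 188 (2008), 309–349.

[CFI] S. Conti, M. Focardi, F. Iurlano, Existence of strong minimizers for the Griffith static fracture model in dimension two, *Ann. Inst. H. Poincaré C* 36 (2019), 455–474.

[DM] G. Dal Maso, Generalised functions of bounded deformation, *J. Eur. Math. Soc.* 15 (2013), 1943–1997.

[DFT] G. Dal Maso, G. Francfort, R. Toader, Quasistatic crack growth in nonlinear elasticity, *Arch. Ration. Mech. Anal.* 176 (2005), 165–225.

[DL] G. Dal Maso, G. Lazzaroni, Quasistatic crack growth in finite elasticity with non-interpenetration, *Ann. Inst. H. Poincaré C* 27 (2010), 257–290.

[DT] G. Dal Maso, R. Toader, A model for the quasi-static growth of brittle fractures: existence and approximation results, *Arch. Ration. Mech. Anal.* 162 (2002), 101–135.

[DCL] E. De Giorgi, M. Carriero, A. Leaci, Existence theorem for a minimum problem with free discontinuity set, *Arch. Ration. Mech. Anal.* 108 (1989), 195–218.

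[FL] G. Francfort, C. Larsen, Existence and convergence for quasi-static evolution in brittle fracture, *Comm. Pure Appl. Math.* 56 (2003), 1465–1500.

[FM] G. Francfort, J.-J. Marigo, Revisiting brittle fracture as an energy minimization problem, *J. Mech. Phys. Solids* 46 (1998), 1319–1342.

[Fr] M. Friedrich, A piecewise Korn inequality in SBD and applications to embedding and density results, *SIAM J. Math. Anal.* 50 (2018), 3842–3918.

[FLS] M. Friedrich, C. Labourie, K. Stinson, Strong existence for free discontinuity problems in linear elasticity, arXiv:2402.09396.

[FS] M. Friedrich, F. Solombrino, Quasistatic crack growth in 2d-linearized elasticity, *Ann. Inst. H. Poincaré C* 35 (2018), 27–64.

[KMM] M. Kružík, P. M. Mariano, D. Mucci, Crack occurrence in bodies with gradient polyconvex energies, arXiv preprint, February 2021.

[La] C. Labourie, Uniform rectifiability of brittle fractures in linear elasticity, arXiv:2602.20381.

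[LW] T. L. Lai, C. Z. Wei, Least squares estimates in stochastic regression models with applications to identification and control of dynamic systems, *Ann. Statist.* 10 (1982), 154–166.

[ST] D. Sleator, R. Tarjan, A data structure for dynamic trees, *J. Comput. System Sci.* 26 (1983), 362–391.
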